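\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\mQ}{\mathbf{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{A Short Proof for Submodular Maximization with\\ Matroid and Packing Constraints in Parallel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ene, Nguyen and Vladu proved that $O(\log^2 n/\eps^3)$ value and gradient queries suffice to maximize a DR-submodular function over a matroid polytope to within $1-1/e-\eps$ if the function is monotone, and to within $1/e-\eps$ in general. By different arguments they obtained the same ratios for packing constraints.

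We give one short proof of all these results, with a better bound: $O(\log(n/\eps)/\eps^2)$ gradient queries suffice over every down-closed convex set. The algorithm is continuous Greedy with the extra rule that no coordinate grows by more than a factor $1+\eps$ in one step. The analysis uses no matroid theory. For $m$ packing constraints, the same analysis gives a parallel algorithm with $O(\log(n/\eps)\log(2m)/\eps^2)$ iterations of nearly linear work, whether or not the function is monotone.
\end{abstract}

\section{Introduction}

A differentiable function $f\colon[0,1]^n\to\R_+$ has \emph{diminishing returns}, or is \emph{DR-submodular}, if none of its partial derivatives increases when a coordinate is raised. The main example is the multilinear extension of a submodular set function. Over a down-closed convex set, the continuous Greedy algorithm \cite{CCPV11} and its variants \cite{FNS11,BLKB17} approximate the maximum of such a function within a factor of nearly $1-1/e$ in the monotone case and nearly $1/e$ in general. They take polynomially many small steps, and each step has to wait for a new gradient.

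Balkanski and Singer \cite{BS18} asked how much of this waiting is necessary. They defined the \emph{adaptivity} of an algorithm as the number of successive batches in which it queries the objective. For set functions they showed that a constant ratio requires $\Omega(\log n/\log\log n)$ batches of polynomial size, already under a cardinality constraint. For that constraint a logarithmic number of rounds is enough to approach both $1-1/e$ \cite{BRS19a,EN19} and $1/e$ \cite{EN20}. Chekuri and Quanrud \cite{CQ19a} treated monotone functions under packing constraints in polylogarithmically many rounds.

Ene, Nguyen and Vladu \cite{ENV19} obtained both ratios for a matroid polytope in $O(\log^2 n/\eps^3)$ rounds. They also obtained both ratios for packing constraints, building on the parallel LP solver of Mahoney, Rao, Wang and Zhang \cite{MRWZ16}. Two independent works gave randomized algorithms for set functions under a matroid constraint. Balkanski, Rubinstein and Singer \cite{BRS19b} use $O(\log n\log(k/\eps)/\eps^3)$ rounds for monotone functions and rank $k$, and Chekuri and Quanrud \cite{CQ19b} use $O(\log^2 n/\eps^3)$ rounds for both cases. These are the three proofs for matroids that we know of. Each has three nested loops: about $1/\eps$ stages of continuous Greedy, a decreasing threshold on the marginal values, and a loop that exhausts the elements above the threshold. Each relies on the exchange structure of the matroid to compare its choices with an optimal solution.

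\subsection{Our techniques and contributions}

We show that a single loop is enough, and that the constraint only needs to be convex and down-closed.

We keep the central idea of \cite{ENV19}. If a step from $\vec{x}$ is \emph{capped} at $\eps\vec{x}$, then the gradient at $(1+\eps)\vec{x}$ gives a valid lower bound on its gain. Our algorithm takes the capped step for which this lower bound is largest. The difficulty is that the usual analysis compares each step with a step towards an optimal solution $\vec{x}^*$, and that step may violate the cap. Three observations deal with this.
\begin{enumerate}
\item A cap that is not tight does not affect optimality. So our step is as good as a step towards $\vec{x}^*$ \emph{with the tight coordinates deleted}.
\item A tight coordinate is multiplied by $1+\eps$. So each coordinate is tight only $O(\log(n/\eps)/\eps)$ times, which is an $\eps$ fraction of the iterations.
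\item The coordinates can be given fixed prices, of total at most $f(\vec{x}^*)$, such that deleting any set of them from $\vec{x}^*$ loses at most its price. So the deletions lose at most $\eps f(\vec{x}^*)$ on average.
\end{enumerate}
What remains is the standard recurrence for continuous Greedy. The argument dispenses with the epochs, thresholds, tight sets and polymatroid exchange lemma of \cite{ENV19}, with the guess of the optimal value, and with a separate algorithm for non-monotone functions.

Several ingredients are borrowed. Counting multiplicative increases of a coordinate is the usual way to bound the running time of parallel packing algorithms \cite{LN93,MRWZ16,ENV19}. The prices are those of Aumann and Shapley \cite{AS74}, and the third observation is a continuous form of the fact that monotone submodular functions are XOS \cite{LLN06}. We handle non-monotone functions by shrinking the set of allowed steps, as Bian, Levy, Krause and Buhmann \cite{BLKB17} do in their version of measured continuous Greedy \cite{FNS11}. Our contribution is the comparison with the optimum after deleting the tight coordinates, together with the use of fixed prices to pay for the deletions.

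\subsection{Our results}

A set $\mP\subseteq[0,1]^n$ is \emph{down-closed} if $\vec{0}\le\vec{x}\le\vec{y}$ and $\vec{y}\in\mP$ imply $\vec{x}\in\mP$.

\begin{theorem}
\label{thm:main}
Let $0<\eps\le 1/2$, and let $\mP\subseteq[0,1]^n$ be non-empty, compact, convex and down-closed. A DR-submodular function $f\colon[0,1]^n\to\R_+$ can be maximized over $\mP$ by an algorithm with these properties:
\begin{itemize}
\item It is deterministic and accesses $f$ only through $\nabla f$;
\item Its approximation ratio is $1-1/e-\eps$ if $f$ is monotone, and $1/e-\eps$ in general;
\item It runs for $O(\log(n/\eps)/\eps^2)$ rounds. A round evaluates $\nabla f$ once and maximizes one linear function over the intersection of $\mP$ with a box.
\end{itemize}
\end{theorem}

For a matroid polytope this implies the main theorem of \cite[Theorem~1]{ENV19}, because $\log(n/\eps)/\eps^2=O(\log n/\eps^3)$ for $n\ge2$. It also removes the assumption made there that the gradient entries are at most $\mathrm{poly}(n/\eps)$ times the optimal value. For $\mP=\{\vec{x}\in[0,1]^n\colon\A\vec{x}\le\vec{1}\}$ it implies the two packing theorems \cite[Theorems~2 and~3]{ENV19}, with no dependence on the number of constraints. In both cases the linear maximization takes polynomial time.

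As in \cite{ENV19}, the matroid result bounds the rounds of queries to $f$, and not the depth of the computation between them. The packing algorithms of \cite{ENV19} have the further merit that this computation is parallel too. We recover this by changing only the choice of the step.

\begin{theorem}
\label{thm:packing}
Let $0<\eps\le1/2$ and $\mP=\{\vec{x}\in[0,1]^n\colon\A\vec{x}\le\vec{1}\}$, where $\A\in\R_+^{m\times n}$. Then there is an algorithm with these properties:
\begin{itemize}
\item It is deterministic and has the approximation ratios of Theorem~\ref{thm:main};
\item It runs for $O(\log(n/\eps)\log(2m)/\eps^2)$ rounds;
\item A round consists of one evaluation of $\nabla f$, one product with each of $\A$ and $\A^\top$, one sort of at most $2n$ numbers, and $O(m+n)$ further real operations of logarithmic depth.
\end{itemize}
\end{theorem}

For monotone functions this is the number of rounds in \cite{ENV19}. For non-monotone functions it improves on their $O(\log(n/\eps)\log(1/\eps)\log(m+n)/\eps^2)$.

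\section{Preliminaries}

{\bf Basic notation.}
Vectors are compared coordinate by coordinate, and $\vec{x}\circ\vec{y}$ is the coordinate-wise product. We fix a maximizer $\vec{x}^*$ of $f$ over $\mP$ and write $\OPT=f(\vec{x}^*)$.

\medskip
{\bf Normalization.}
Let $b_i=\max_{\vec{x}\in\mP}x_i$. We discard the coordinates with $b_i=0$, and replace $f$ by $\vec{x}\mapsto f(\vec{b}\circ\vec{x})$ and $\mP$ by $\{\vec{x}\colon\vec{b}\circ\vec{x}\in\mP\}$. All hypotheses are preserved. Now $\mP$ contains every standard basis vector, and so $\frac1n\vec{1}\in\mP$. For a matroid this step deletes the loops. For packing constraints it divides column $i$ of $\A$ by $\max\{1,\max_j\A_{ji}\}$.

\medskip
{\bf DR-submodular functions.}
As in \cite{ENV19}, $f$ is differentiable, so DR-submodularity means that $\nabla f(\vec{x})\ge\nabla f(\vec{y})$ whenever $\vec{x}\le\vec{y}$. For such a pair of points, $f$ is therefore concave on the segment between them, and
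\begin{equation}
\label{eq:concave}
\ip{\nabla f(\vec{y})}{\vec{y}-\vec{x}}\;\le\; f(\vec{y})-f(\vec{x})\;\le\;\ip{\nabla f(\vec{x})}{\vec{y}-\vec{x}}.
\end{equation}
The first lemma is standard (compare \cite{FNS11,BLKB17}). The second provides the prices.

\begin{lemma}
\label{lem:basic}
For $\eta\ge0$ and $(1+\eta)\vec{x},\vec{y},\vec{o}\in[0,1]^n$, we have
\[
f((1+\eta)\vec{x})\le(1+\eta)f(\vec{x})
\qquad\text{and}\qquad
f(\vec{y}+(\vec{1}-\vec{y})\circ\vec{o})\ge(1-\|\vec{y}\|_\infty)f(\vec{o}).
\]
\end{lemma}
\begin{proof}
Both follow from $f\ge0$ and concavity on a segment. For the first, use the segment from $\vec{0}$ to $(1+\eta)\vec{x}$. For the second, we may assume that $\theta=\|\vec{y}\|_\infty>0$. The point on the left is $(1-\theta)\vec{o}+\theta\vec{z}$, where $\vec{z}=\vec{o}+\theta^{-1}\vec{y}\circ(\vec{1}-\vec{o})$ satisfies $\vec{o}\le\vec{z}\le\vec{1}$.
\end{proof}

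\begin{lemma}
\label{lem:prices}
There is a vector $\vec{w}\ge\vec{0}$ with $\sum_i w_i\le\OPT$ such that
\[
f((\vec{1}-\vec{s})\circ\vec{x}^*)\ge\OPT-\ip{\vec{w}}{\vec{s}}\qquad\text{for all }\vec{s}\in[0,1]^n.
\]
\end{lemma}
\begin{proof}
Let $w_i=x_i^*\int_0^1\nabla_i f(\tau\vec{x}^*)\,d\tau$, so that $\sum_i w_i=\OPT-f(\vec{0})\le\OPT$. If $x_i^*>0$, then lowering this coordinate keeps $\vec{x}^*$ feasible. Hence $\nabla_i f(\tau\vec{x}^*)\ge\nabla_i f(\vec{x}^*)\ge0$, and so $\vec{w}\ge\vec{0}$. For $\vec{o}=(\vec{1}-\vec{s})\circ\vec{x}^*\le\vec{x}^*$ we have
\[
f(\vec{o})-f(\vec{0})=\int_0^1\ip{\nabla f(\tau\vec{o})}{\vec{o}}\,d\tau
\ge\int_0^1\ip{\nabla f(\tau\vec{x}^*)}{\vec{o}}\,d\tau
=\ip{\vec{w}}{\vec{1}-\vec{s}},
\]
and the right side equals $\OPT-f(\vec{0})-\ip{\vec{w}}{\vec{s}}$.
\end{proof}

\section{Maximization with a matroid or any down-closed constraint}
\label{sec:main}

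This section proves Theorem~\ref{thm:main} using Algorithm~\ref{alg:main} with $\eta=\eps$. We keep $\eta\le\eps$ as a separate symbol because Section~\ref{sec:packing} uses a smaller value. We assume $\eps\le1/6$ and prove the ratios with a loss of $6\eps$; the theorem follows by running the algorithm with $\eps/6$.

\begin{algorithm}[ht]
\caption{Capped continuous Greedy, for monotone and non-monotone $f$.}
\label{alg:main}
\begin{algorithmic}[1]
\State $T\gets\lceil 2\ln(n/\eps)/(\eps\eta)\rceil$, \quad $\gamma\gets(1-2\eps)/T$, \quad $\vec{x}\gets\frac{\eps}{n}\vec{1}$
\For{$t\gets0$ to $T-1$}
  \State $\vec{c}\gets\nabla f((1+\eta)\vec{x})$
  \State $\mQ\gets\{\vec{u}\in\gamma\mP\colon\vec{u}\le\gamma(\vec{1}-\vec{x})\}$
  \State Choose $\vec{d}$ to maximize $\ip{\vec{c}}{\vec{d}}$ subject to $\vec{d}\in\mQ$ and $\vec{d}\le\eta\vec{x}$ \label{line:step}
  \State $\vec{x}\gets\vec{x}+\vec{d}$
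\EndFor
\State \Return $\vec{x}$
\end{algorithmic}
\end{algorithm}

{\bf Analysis of the approximation guarantee.}
Let $\vec{x}^{(t)}$ be the solution after $t$ iterations. The initial point is in $\eps\mP$ and each step is in $\gamma\mP$. By convexity, $\vec{x}^{(t)}\in(\eps+t\gamma)\mP\subseteq(1-\eps)\mP$. Thus all iterates are feasible and all queries lie in $[0,1]^n$.

We first show that each step competes with every step in $\mQ$, once the tight coordinates are deleted.

\begin{lemma}
\label{lem:step}
In each iteration $t$ there is a vector $\vec{s}=\vec{s}^{(t)}\in[0,1]^n$ such that
\begin{itemize}
\item[(a)] $\eta\,\vec{s}\circ\vec{x}\le\vec{d}\le\eta\vec{x}$ and $\vec{d}\le\gamma(\vec{1}-\vec{x})$;
\item[(b)] $\ip{\vec{c}}{\vec{d}}\ge\ip{\vec{c}}{(\vec{1}-\vec{s})\circ\vec{u}}$ for all $\vec{u}\in\mQ$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $s_i=1$ if $d_i=\eta x_i$, and $s_i=0$ otherwise. Then (a) holds. Since $\mQ$ is convex and down-closed, it contains $(1-\theta)\vec{d}+\theta(\vec{1}-\vec{s})\circ\vec{u}$ for all $\theta\in[0,1]$. For small $\theta>0$ this point is also at most $\eta\vec{x}$, because the coordinates with $s_i=1$ have decreased and the others had slack. So its inner product with $\vec{c}$ is at most that of $\vec{d}$, which is (b).
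\end{proof}

Next we show that no coordinate is deleted often.

\begin{lemma}
\label{lem:rare}
For each coordinate $i$, we have $\sum_{t<T}s_i^{(t)}\le\eps T$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:step}(a) and the inequality $1+a\ge e^{a/2}$ for $a\in[0,1]$,
\[
1\ge x_i^{(T)}\ge\frac{\eps}{n}\prod_{t<T}\bigl(1+\eta s_i^{(t)}\bigr)\ge\frac{\eps}{n}\exp\Bigl(\frac{\eta}{2}\sum_{t<T}s_i^{(t)}\Bigr).
\]
Hence the sum is at most $2\ln(n/\eps)/\eta\le\eps T$.
\end{proof}

We now derive the recurrence of continuous Greedy, with an extra term for the price of the deletions. Let $\beta_t=1$ if $f$ is monotone, and $\beta_t=(1-\gamma)^t$ otherwise.

\begin{lemma}
\label{lem:gain}
For each iteration $t$,
\[
f(\vec{x}^{(t+1)})\ge(1-\gamma)f(\vec{x}^{(t)})+\gamma\bigl((\beta_t-3\eps)\OPT-\ip{\vec{w}}{\vec{s}^{(t)}}\bigr).
\]
\end{lemma}
\begin{proof}
Drop the superscript $t$, and put $\vec{y}=(1+\eta)\vec{x}$ and $\vec{o}=(\vec{1}-\vec{s})\circ\vec{x}^*$. The vector $\vec{u}=\gamma(\vec{1}-\vec{y})\circ\vec{x}^*$ lies in $\mQ$. Therefore
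\begin{align*}
f(\vec{x}+\vec{d})-f(\vec{x})
&\ge\ip{\nabla f(\vec{y})}{\vec{d}} &&\text{by \eqref{eq:concave} and }\vec{x}\le\vec{x}+\vec{d}\le\vec{y}\\
&\ge\gamma\ip{\nabla f(\vec{y})}{(\vec{1}-\vec{y})\circ\vec{o}} &&\text{by Lemma~\ref{lem:step}(b)}\\
&\ge\gamma\bigl(f(\vec{y}+(\vec{1}-\vec{y})\circ\vec{o})-f(\vec{y})\bigr) &&\text{by \eqref{eq:concave}.}
\end{align*}
Lemma~\ref{lem:basic} and $\vec{x}\in\mP$ give $f(\vec{y})\le f(\vec{x})+\eps\,\OPT$. It remains to show that
\[
f(\vec{y}+(\vec{1}-\vec{y})\circ\vec{o})\ge(\beta_t-2\eps)\OPT-\ip{\vec{w}}{\vec{s}}.
\]
If $f$ is monotone, the left side is at least $f(\vec{o})$, and Lemma~\ref{lem:prices} applies. Otherwise it is at least $(1-\|\vec{y}\|_\infty)\OPT-\ip{\vec{w}}{\vec{s}}$, by Lemmas~\ref{lem:basic} and~\ref{lem:prices}. Every step satisfies $\vec{d}\le\gamma(\vec{1}-\vec{x})$, so $1-x_i\ge(1-\gamma)^t(1-\eps)\ge\beta_t-\eps$ for all $i$. Hence $1-\|\vec{y}\|_\infty\ge\beta_t-2\eps$.
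\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm has $T=O(\log(n/\eps)/\eps^2)$ rounds of the stated form. By Lemmas~\ref{lem:prices} and~\ref{lem:rare}, $\gamma\sum_{t<T}\ip{\vec{w}}{\vec{s}^{(t)}}\le\eps\,\OPT$. Unrolling Lemma~\ref{lem:gain}, and using $f(\vec{x}^{(0)})\ge0$ and $\gamma T\le1$, we get
\[
f(\vec{x}^{(T)})\ge(\rho-4\eps)\OPT,\qquad\text{where }\rho=\gamma\sum_{t<T}(1-\gamma)^{T-1-t}\beta_t.
\]
If $f$ is monotone, then $\rho=1-(1-\gamma)^T\ge1-e^{-1+2\eps}\ge1-1/e-2\eps$. Otherwise $\rho=\gamma T(1-\gamma)^{T-1}\ge(1-2\eps)(1-1/T)^{T-1}\ge1/e-2\eps$.
\end{proof}

{\bf Computing the step.}
Line~\ref{line:step} makes no query to $f$. For packing constraints it is an explicit linear program. For a matroid with rank function $r$, its feasible region is a polymatroid intersected with a box, which is again a polymatroid. Edmonds' greedy algorithm \cite{Edm70} therefore solves it: go through the coordinates with $c_i>0$ in decreasing order of $c_i$, and raise each as far as possible. Raising coordinate $i$ requires minimizing the submodular function $\gamma r(S)-\sum_{j\in S}d_j$ over the sets $S\ni i$. This is the same polynomial-time operation that \cite{ENV19} uses.

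\medskip
{\bf Set functions.}
Suppose that $f$ is the multilinear extension of a submodular set function $g\ge0$, that $\mP$ is the polytope of a loopless matroid, and that only values of $g$ can be queried. By subadditivity these values lie in $[0,n\,\OPT]$. Each entry of $\vec{c}$ is an expected marginal value of $g$. By Hoeffding's inequality, one batch of $\mathrm{poly}(n/\eps)$ samples per iteration estimates all entries in all iterations to within $\eps\,\OPT/n$, with probability at least $1-\eps$. Since $\mQ\subseteq[0,\gamma]^n$, Lemma~\ref{lem:step}(b) then holds for the true gradient up to an error of $\gamma\eps\,\OPT$, which costs at most $\eps\,\OPT$ in total. Randomized pipage rounding \cite{CCPV11,Von13} turns any $\vec{x}\in\mP$ into an independent set of expected value at least $f(\vec{x})$, without querying $g$. So both ratios are also achieved in expectation for set functions, in $O(\log(n/\eps)/\eps^2)$ rounds of value queries.

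\section{Parallel maximization with packing constraints}
\label{sec:packing}

This section proves Theorem~\ref{thm:packing}. Let $\mP=\{\vec{x}\in[0,1]^n\colon\A\vec{x}\le\vec{1}\}$ and $\eta=\eps/(1+\ln m)$.

\medskip
{\bf High level overview of the approach.}
The analysis above needs only two facts about line~\ref{line:step}: the iterates stay in $\mP$, and Lemma~\ref{lem:step} holds. We obtain both without solving a linear program. Following \cite{MRWZ16,ENV19}, we merge the constraints into the softmax potential
\[
\Phi(\vec{x})=\eta\ln\sum_{j=1}^m e^{(\A\vec{x})_j/\eta},
\qquad\text{which satisfies}\qquad
\|\A\vec{x}\|_\infty\le\Phi(\vec{x})\le\|\A\vec{x}\|_\infty+\eta\ln m.
\]
We also use their update formula and their second-order estimate of $\Phi$. We clip the update, and we choose its multiplier so that $\Phi$ grows by at most $\gamma$ in each iteration.

\medskip
{\bf The step.}
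Let $\vec{p}=\nabla\Phi(\vec{x})=\A^\top\vec{q}$, where $\vec{q}$ is the probability vector with $q_j$ proportional to $e^{(\A\vec{x})_j/\eta}$. Note that $\ip{\vec{p}}{\vec{u}}\le\gamma$ for all $\vec{u}\in\mQ$. Given $\lambda\ge0$, let $s_i=0$ if $c_i\le0$, and otherwise let
\[
s_i=\text{the point of }\Bigl[0,\frac{\gamma(1-x_i)}{\eta x_i}\Bigr]\text{ nearest to }1-\frac{\lambda p_i}{c_i}.
\]
Put $\vec{d}=\eta\,\vec{s}\circ\vec{x}$ and $C(\lambda)=\ip{\vec{p}}{(\vec{1}+\vec{s})\circ\vec{d}}$. The function $C$ is continuous and non-increasing, and it vanishes for large $\lambda$. In place of line~\ref{line:step}, we take the step $\vec{d}$ given by the least $\lambda\ge0$ with $C(\lambda)\le\gamma$. Thus $\lambda=0$ or $C(\lambda)=\gamma$.

\medskip
{\bf Analysis of the approximation guarantee.}
By construction $\vec{s}\in[0,1]^n$ and Lemma~\ref{lem:step}(a) holds. In particular $\vec{x}^{(t)}\le(\eps+t\gamma)\vec{1}\le(1-\eps)\vec{1}$, so all iterates and queries lie in $[0,1]^n$.

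\begin{lemma}
\label{lem:packing-step}
The new step satisfies Lemma~\ref{lem:step}(b).
\end{lemma}
\begin{proof}
Let $\vec{u}\in\mQ$. For each $i$ we have $(c_i(1-s_i)-\lambda p_i)(u_i-d_i)\le0$. Indeed, if the first factor is negative then $d_i=0\le u_i$, and if it is positive then $d_i=\gamma(1-x_i)\ge u_i$. Summing over $i$ and using $\lambda\ip{\vec{p}}{\vec{u}}\le\lambda\gamma=\lambda C(\lambda)$ gives
\[
\ip{\vec{c}}{(\vec{1}-\vec{s})\circ\vec{u}}
\le\ip{\vec{c}}{(\vec{1}-\vec{s})\circ\vec{d}}+\lambda\ip{\vec{p}}{\vec{u}-\vec{d}}
\le\ip{\vec{c}}{(\vec{1}-\vec{s})\circ\vec{d}}+\lambda\ip{\vec{p}}{\vec{s}\circ\vec{d}}.
\]
The right side is at most $\ip{\vec{c}}{\vec{d}}$, because $\lambda p_i\le c_i$ whenever $s_i>0$.
\end{proof}

\begin{lemma}
\label{lem:packing-feasible}
For all $t\le T$ we have $\Phi(\vec{x}^{(t)})\le2\eps+t\gamma\le1$, and hence $\vec{x}^{(t)}\in\mP$.
\end{lemma}
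\begin{proof}
Since $\vec{x}^{(0)}\in\eps\mP$, we have $\Phi(\vec{x}^{(0)})\le\eps+\eta\ln m\le2\eps$. Suppose the claim holds for the current $\vec{x}$, so that $\A\vec{x}\le\vec{1}$. Then $a_j=(\A\vec{d})_j/\eta=\sum_i\A_{ji}x_is_i$ lies in $[0,1]$, and Cauchy--Schwarz gives $a_j^2\le\sum_i\A_{ji}x_is_i^2$. Using $\ln z\le z-1$ and $e^{a_j}\le1+a_j+a_j^2$, we obtain
\[
\Phi(\vec{x}+\vec{d})-\Phi(\vec{x})=\eta\ln\sum_j q_je^{a_j}
\le\eta\sum_j q_j(a_j+a_j^2)
\le\eta\sum_i p_ix_i(s_i+s_i^2)=C(\lambda)\le\gamma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
By Lemmas~\ref{lem:packing-step} and~\ref{lem:packing-feasible}, the proofs of Lemmas~\ref{lem:rare} and~\ref{lem:gain} and of the ratios in Theorem~\ref{thm:main} apply unchanged. The number of rounds is $T=O(\log(n/\eps)\log(2m)/\eps^2)$. Computing $\vec{p}$ takes $m$ exponentials, a normalization, and one product with each of $\A$ and $\A^\top$. Each $s_i$ is piecewise linear in $\lambda$ with at most two breakpoints, so $C$ is piecewise quadratic with at most $2n$ breakpoints. After sorting these, prefix sums give the coefficients of all the pieces. Then either $C(0)\le\gamma$ and $\lambda=0$, or we find $\lambda$ by solving $C(\lambda)=\gamma$ on the first piece where $C$ reaches $\gamma$, which takes at most one square root.
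\end{proof}

\end{document}
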